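\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Random self-reducibility of short vector problems in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

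\begin{abstract}
Finding one short vector in a random module lattice is shown to be as hard as finding short independent vectors in every module lattice of the same rank over the same number field. The reduction is uniform in the rank, and for ordinary lattices of dimension $n$ it loses a factor $O(n)$. We deduce rank-preserving hardness theorems for a single random congruence and for Ring-SIS.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random lattices and the worst case}

Few computational problems are known to be as hard for a random input as for the worst one. The search for short lattice vectors is the most prominent example, and a large part of modern cryptography rests on this fact. Write $\lambda_1(M)\le\dots\le\lambda_n(M)$ for the successive minima of an $n$-dimensional lattice $M$. The problem $\gamma$-SIVP asks for $n$ linearly independent vectors in $M$ of length at most $\gamma\lambda_n(M)$. Ajtai \cite{Aj} discovered that it can be solved for all $M$, with $\gamma$ polynomial in $n$, as soon as one can find short vectors in certain random lattices. Micciancio and Regev \cite{MR} brought $\gamma$ down to $n(\log n)^{O(1)}$.

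The random lattices in these theorems have dimension about $n\log n$. It is natural to ask for a genuine \emph{self-reduction}: is a random lattice, in the sense of the invariant measure of Siegel \cite{Si}, as hard as the worst lattice of the \emph{same} dimension? The question is especially pressing for lattices that are modules over a number ring, where a change of the rank by one may change the nature of the problem.

Let $K$ be a number field of degree $d$ with ring of integers $\OO$, absolute discriminant $\Delta$ and root discriminant $\delta=\Delta^{1/d}$. A \emph{module lattice} of rank $r$ is an $\OO$-submodule of $K_\R^r=(K\otimes\R)^r$ that is a lattice of full dimension $n=rd$. Its covolume is denoted by $\det L$. The module lattices of covolume one carry an invariant probability measure $\mu$. As a finite model of $\mu$ we take the uniform measure on
\[
\LL_r(X)=\{\text{submodules } L\subseteq\OO^r \text{ with } [\OO^r:L]\le X\}.
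\]
Let $\gamma\ge1$ and $\eps>0$. A \emph{$(\gamma,\eps)$-solver} for a finite family of lattices is a possibly randomized oracle which, given the Hermite normal form of a uniformly random member $L$, returns with probability at least $\eps$ a vector
\begin{equation}\label{short}
0\ne v\in L,\qquad \|v\|\le\gamma\sqrt n\,(\det L)^{1/n}.
\end{equation}
By Minkowski's theorem, any nonzero $v\in L$ of length at most $\gamma\lambda_1(L)$ qualifies.

For $r=1$ a self-reduction was found by de Boer, Ducas, Pellet-Mary and Wesolowski \cite{BDPW}; see also \cite{FPSW}. Recently de Boer, Page, Toma and Wesolowski \cite{BPTW} obtained one for SIVP in each \emph{fixed} rank $r\ge2$, with a loss $(d\delta)^{O_r(1)}$ in the approximation factor. Both results assume the Riemann hypothesis for Hecke $L$-functions. They do not cover growing rank, and in particular not the classical case $K=\Q$. In that case Gama, Izabach\`ene, Nguyen and Xie \cite{GINX} extended Ajtai's theorem to random sublattices of $\Z^n$ with any sufficiently large quotient, but the worst-case dimension remains smaller than $n$. The same is true of the module version of Langlois and Stehl\'e \cite{LS}. Our main result answers the question for all ranks.

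Put $\vartheta=(1-\beta)^{-1}$, where $\beta$ is the largest zero of $\zeta_K$ in $[1/2,1)$, and $\vartheta=2$ if there is no such zero.

\begin{theorem}\label{thm1}
There is an absolute constant $C$ such that the following holds. Let $r\ge1$, $n=rd\ge2$ and $X\ge(2^n\delta)^{Cn}$. Given a $(\gamma,\eps)$-solver for $\LL_r(X)$, one can solve $\gamma'$-SIVP with
\[
\gamma'\ll\gamma\,\delta\sqrt{r(r+\log d)}
\]
for every module lattice $M\subseteq K^r$. The algorithm is randomized, and its expected running time is polynomial in the length of the input, $\log X$, $1/\eps$ and $\vartheta$.
\end{theorem}

For $K=\Q$ this gives $\gamma'\ll\gamma n$. For cyclotomic fields we have $\delta\le d$, and the loss is $O(n\sqrt{1+r^{-1}\log d})$.

No hypothesis on $L$-functions is made. A real zero close to $1$ would affect only the running time, and by the work of Stark \cite{St} we have
\begin{equation}\label{stark}
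\vartheta\ll\log(3\Delta)+\delta\quad\text{if $K/\Q$ is normal},\qquad \vartheta\ll d!\log(3\Delta)+\delta\quad\text{always}.
\end{equation}
So the reduction takes polynomial time for all normal fields with $\delta\le d^{O(1)}$, including all cyclotomic fields. The zero-free half-planes of the recent preprints \cite{OA,Li} give better bounds for $\vartheta$; we do not use them.

The next statement justifies our finite model.

\begin{prop}\label{haar}
Let $X\ge(2^n\delta)^{Cn}$. A uniformly random $L\in\LL_r(X)$ and a $\mu$-random lattice $\Lambda$ can be coupled so that, with probability $1-O(2^{-n})$, we have $L=cg\Lambda$ with $c>0$ and $g\in\mathrm{GL}_r(K_\R)$, $\|g-\one\|\le2^{-n}$.
\end{prop}

The coupling simply applies a small random matrix to $L$. Hence an algorithm that finds short vectors in $\mu$-random lattices yields a solver for $\LL_r(X)$, whichever encoding of the lattice it expects, as long as this encoding can be generated from an arbitrary basis.

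\subsection{The method}

As in \cite{BDPW,BPTW}, we pass from $M$ to a random submodule $M'$ and apply a random linear map. In those papers the resulting distribution is analyzed by means of the spectral gap of a Hecke operator. In large rank a spectral gap is not enough (see Subsection \ref{numer}), and we compute the distribution directly.

Suppose that $M'$ is chosen with probability proportional to $[M:M']^{-r}$, and that $h$ is a matrix with Gaussian density $\phi$. The lattice $h^{-1}M'$ equals $L$ precisely when $h$ maps $L$ onto $M'$. For this particular exponent all Jacobians cancel, and the weight of $L$ becomes essentially
\begin{equation}\label{theta}
\det\Hom(L,M)\sum_{f\in\Hom(L,M)}\phi(f).
\end{equation}
This is the unfolding familiar from the zeta integrals of Godement and Jacquet \cite{GJ}. The expression \eqref{theta} is a Riemann sum for $\int\phi=1$. By Poisson summation it is close to $1$ once the width of $\phi$ exceeds the smoothing parameter, in the sense of \cite{MR}, of the $rn$-dimensional lattice $\Hom(L,M)$. A mean value estimate bounds this parameter for almost all $L$ in terms of $\lambda_n(M)$ alone. In particular, lattices $M$ high in the cusp need no special treatment.

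Since we use submodules of all indices, we need nothing about the distribution of prime ideals. What we do need is a comparison of a truncated Euler product with the residue of $\zeta_K$, and this is the source of $\vartheta$.

\subsection{Two applications to a fixed modulus}

The random lattices met in practice are defined by congruences to a prescribed modulus of moderate size. For $r\ge2$, a nonzero ideal $\fn\subseteq\OO$ and $a\in(\OO/\fn)^{r-1}$ let
\begin{equation}\label{cyclic}
L(\fn,a)=\{(x_1,x')\in\OO\oplus\OO^{r-1}: x_1\equiv a\cdot x' \bmod \fn\}.
\end{equation}
For $K=\Q$ and a prime modulus these are the lattices of Goldstein and Mayer \cite{GM}, the usual test cases for reduction algorithms.

\begin{theorem}\label{thm2}
Let $K=\Q$, $n\ge2$, and let $q\ge(\gamma n^C)^n$ be any integer. Given a $(\gamma,\eps)$-solver for the lattices $L(q,a)\subseteq\Z^n$, one can solve $O(\gamma n)$-SIVP for every lattice of dimension $n$, in expected time polynomial in the length of the input, $\log q$ and $1/\eps$.
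\end{theorem}

Over a cyclotomic field, finding a short vector in $L(q,a)$ is the Ring-SIS problem with $r$ ring elements, in normal form. Its hardness was derived in \cite{LM,PR} from that of \emph{rank one} lattices. We show that it captures the full rank.

\begin{theorem}\label{thm3}
Let $K$ be cyclotomic, $r\ge2$, and let $q\ge\gamma^{r+2}n^{Cr}$ be a prime number. Given a $(\gamma,\eps)$-solver for the lattices $L(q,a)\subseteq\OO^r$, one can solve $\gamma^{1+1/r}n^{O(1)}$-SIVP for every module lattice $M\subseteq K^r$, in expected time polynomial in the length of the input, $\log q$ and $1/\eps$.
\end{theorem}

Conversely, $\lambda_n(L(q,a))\le n^{O(1)}q^{1/r}$ for most $a$, see \eqref{minima}. Ring-SIS with $r$ elements and worst-case SIVP in rank $r$ are therefore equivalent up to polynomial factors, already for $r=2$. We have not tried to optimize the exponents of $n$ in Theorem \ref{thm3}.

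\subsection{The size of the index}\label{numer}

The following informal comparison for $K=\Q$ is not needed for the proofs. A reduction of Ajtai's type from dimension $k$ to sublattices of index $q$ in $\Z^n$ makes progress only if $q^{1/k}$ exceeds the length in \eqref{short}, which is larger than $q^{1/n}$. This allows $k=(1-\eta)n$ at the cost of a factor $n^{O(1/\eta)}$, but never $k=n$.

Passing to a sublattice of index $Y$ preserves the dimension and costs a factor $Y^{1/n}$. A set of lattices of bounded mutual distortion has $\mu$-measure roughly $n^{-n^2/2}$, and the normalized Hecke operator of prime index $Y$ has norm about $Y^{-1/2}$ on functions of mean zero. The spectral gap therefore guarantees equidistribution only for $Y\approx n^{n^2/2}$, and the resulting loss is worse than that of the LLL algorithm. On the other hand, there are about $Y^n$ sublattices of index at most $Y$, so equidistribution is impossible below $Y\approx n^{n/2}$. For $M=\Z^n$ the sublattices that matter in our proof have index $n^{n/2}e^{O(n)}$, which is this threshold. The loss $n$ is the product of $Y^{1/n}$ and the factor $\sqrt n$ in \eqref{short}.

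\medskip

\textbf{Plan of the paper.} Section \ref{sec2} collects facts on Gaussian sums and module lattices. Section \ref{sec3} contains the analytic number theory. In Section \ref{sec4} we sample random submodules and prove Proposition \ref{haar}. Theorem \ref{thm1} is proved in Section \ref{sec5}, in a more flexible form from which Theorems \ref{thm2} and \ref{thm3} are deduced in Section \ref{sec6}.

\section{Notation and standard facts}\label{sec2}

\subsection{Conventions}

Throughout $n\ge2$, and all implied constants are absolute. The letter $C$ in a hypothesis stands for an absolute constant that is large enough for the argument at hand.

The field $K$ is part of the input and is given by the multiplication table of an integral basis. Arithmetic with ideals and modules and the factorization of a rational prime in $\OO$ then take randomized polynomial time \cite{Le}. Our algorithms are given $\eps$ and an upper bound for $\vartheta$. ``Polynomial time'' means expected time polynomial in the quantities listed in the relevant theorem. An algorithm for short vectors has to succeed with probability at least $1/2$. Repeating it and keeping the best answer makes the probability of failure exponentially small.

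\subsection{Euclidean lattices}

Let $\rho(x)=e^{-\pi\|x\|^2}$ and $\rho(S)=\sum_{x\in S}\rho(x)$. Let $H$ be a lattice of dimension $k$ with dual $H^\vee$. For any vector $c$ and any $s\ge1$, Poisson summation gives
\begin{equation}\label{poisson}
\begin{gathered}
|\det H\cdot\rho(H+c)-1|\le\rho(H^\vee\setminus0),\\
\rho(H+c)\le\rho(H),\qquad\rho(H/s)\le s^k\rho(H).
\end{gathered}
\end{equation}
From Banaszczyk \cite[Lemma 1.5, Theorem 2.1]{Ba} we quote
\begin{equation}\label{bana}
\rho(\{x\in H:\|x\|\ge\sqrt k\})\le5^{-k}\rho(H),\qquad\lambda_k(H^\vee)\le k/\lambda_1(H).
\end{equation}

From $k$ independent vectors of length at most $B$ in $H$ one can compute a basis with vectors of length at most $kB$ \cite[Lemma 7.1]{MG}. The LLL algorithm \cite{LLL} solves $4^k$-SIVP in polynomial time, and $2$-SIVP can be solved in time $2^{O(k)}$ times a polynomial \cite{MV}. These constants leave room to replace an irrational Gram matrix by a rational approximation.

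The next lemma is standard; compare \cite{MR,Re}.

\begin{lemma}\label{gauss}
Suppose that $\rho(\frac12H^\vee)\le1.1$. Fix a vector $c$, and give each $h\in H$ the mass $\nu(h)=\det H\cdot\rho(h-c)$. Then $0.9\le\nu(H)\le1.1$, every linear hyperplane has mass at most $0.55$, and
\[
\nu(\{h:\langle h-c,y\rangle\ge s\})\le1.1e^{-\pi s^2}\qquad(\|y\|\le1,\ s\ge0).
\]
\end{lemma}

\begin{proof}
The first claim is in \eqref{poisson}. Let $y$ be a unit vector. The function $\rho(h-c)e^{-3\pi\langle h,y\rangle^2}$ agrees with $\rho(h-c)$ on $y^\perp$, and its Fourier transform at $\xi$ is at most $\frac12\rho(\xi/2)$ in absolute value. Poisson summation gives the second claim. If $\langle h-c,y\rangle\ge s$, then $\rho(h-c)\le e^{-\pi s^2}\rho(h-c-sy)$, and the third claim follows from \eqref{poisson}.
\end{proof}

\subsection{Module lattices}

For a vector or matrix $x$ over $K_\R$ let $\|x\|^2$ be the sum of $|\sigma(x_i)|^2$ over all entries $x_i$ and all $d$ embeddings $\sigma:K\to\mathbb{C}$. Then $\det\OO^r=\Delta^{r/2}$. Let $\fd$ be the different.

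An \emph{ideal lattice} is a set $J=z\fa$ with $z\in K_\R^\times$ and a fractional ideal $\fa$. These form a group, and the norm $\Nm J=\Delta^{-1/2}\det J$ is multiplicative. A nonzero $x\in J$ satisfies $\prod_\sigma|\sigma(x)|\ge\Nm J$, so that
\begin{equation}\label{amgm}
\lambda_1(J)\ge\sqrt d\,(\Nm J)^{1/d}.
\end{equation}
For the same reason distinct points of $J$ have distance at least $(\Nm J)^{1/d}$ in the norm $\max_\sigma|\sigma(x)|$, and a packing argument shows that
\begin{equation}\label{pack}
\#\{x\in J:\|x\|\le B\}\le(3B)^d/\Nm J\qquad\text{if } B^d\ge\Nm J.
\end{equation}
The dual of $J$ is isometric to $(\fd J)^{-1}$. If $\Nm J\le1/\Delta$, then \eqref{amgm} and \eqref{bana} give $\rho(J^\vee)\le2$. An ideal lattice of larger norm is a dilate of one of norm $1/\Delta$. Hence
\begin{equation}\label{idealtheta}
\rho(J)\le\begin{cases}2/\det J,&\Nm J\le1/\Delta,\\ 2\sqrt\Delta,&\Nm J\ge1/\Delta.\end{cases}
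\end{equation}

Let $E$ be the space of $r\times r$ matrices over $K_\R$, of real dimension $D=rn$. For $f\in E$ we denote by $\|f\|_\op$ and $|f|$ the operator norm and the absolute determinant of $f$ as a real linear map of $K_\R^r$. We have $\|f\|_\op\le\|f\|\le\sqrt n\|f\|_\op$. Multiplication by $f$ on $E$ has Jacobian $|f|^r$, and inversion has Jacobian $|f|^{-2r}$ at $f$.

For module lattices $L,M$ put $\Hom(L,M)=\{f\in E:fL\subseteq M\}$. Each module lattice is the image of a direct sum of ideals under an invertible matrix. Computing entry by entry, with the pairing $\mathrm{Tr}_{K/\Q}\mathrm{tr}(fy)$, we find
\begin{equation}\label{hom}
\begin{gathered}
\det\Hom(L,M)=\Delta^{r^2/2}\Big(\frac{\det M}{\det L}\Big)^r,\\
\Hom(L,M)^\vee\cong\Hom(M,\fd^{-1}L),
\end{gathered}
\end{equation}
where $\cong$ denotes an isometry. Let $L^*=\{y\in K_\R^r:y\cdot L\subseteq\OO\}$. Then $L^{**}=L$, and $\Hom(L,\OO^r)$ consists of the matrices with rows in $L^*$. Since $L^*\cong(\fd^{-1}L)^\vee$, we have
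\begin{equation}\label{transfer}
\lambda_n(L^*)\le n/\lambda_1(\fd^{-1}L).
\end{equation}

The worst-case lattice will enter our analysis through the following lemma.

\begin{lemma}\label{flag}
Let $M\subseteq K^r$ be a module lattice. There are ideal lattices $J_1,\dots,J_r$ with $(\Nm J_i)^{1/d}\le\lambda_n(M)/\sqrt d$ such that for every module lattice $L$
\[
\rho(\Hom(M,L))\le\prod_{i=1}^r\rho(J_i^{-1}L).
\]
\end{lemma}

\begin{proof}
Choose $m_1,\dots,m_r\in M$, independent over $K$ and of length at most $\lambda_n(M)$. Gram--Schmidt orthogonalization at each embedding gives a unitary matrix with columns $u_1,\dots,u_r$ such that $m_i\in z_iu_i+\sum_{j<i}K_\R u_j$, where $z_i\in K_\R^\times$ and $\|z_i\|\le\lambda_n(M)$. The coefficients of $m_i$ in the elements of $M\cap(Km_1+\dots+Km_i)$ form a fractional ideal $\fa_i\supseteq\OO$. Put $J_i=z_i\fa_i$. The bound for its norm follows from \eqref{amgm}.

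For $y\in E$ we have $\rho(y)=\prod_i\rho(yu_i)$. If $y,y'\in\Hom(M,L)$ agree on $u_1,\dots,u_{i-1}$, then $J_i(y-y')u_i\subseteq L$. So once $yu_1,\dots,yu_{i-1}$ are fixed, $yu_i$ is confined to a coset of $J_i^{-1}L$. We sum over $yu_r,\dots,yu_1$ in this order and apply \eqref{poisson} each time.
\end{proof}

\section{Counting submodules}\label{sec3}

\subsection{The zeta function}

Let $M$ be a module lattice of rank $r$ and $M_1$ a direct summand of rank one. Fix a nonzero ideal $\fe\subseteq\OO$ and a submodule $\bar L\subseteq M/M_1$ of finite index. The submodules $L\subseteq M$ with $L\cap M_1=\fe M_1$ and image $\bar L$ have index $\Nm\fe\,[M/M_1:\bar L]$, and their number is
\begin{equation}\label{ext}
\#\Hom_\OO(\bar L,M_1/\fe M_1)=\Nm\fe^{r-1}.
\end{equation}
By induction we recover the classical formula
\[
\sum_{L\subseteq M}[M:L]^{-s}=\prod_{i=0}^{r-1}\zeta_K(s-i).
\]
In particular the number of submodules of given index does not depend on $M$. The residue at $s=r$ is $\kappa_r=\kappa_1\zeta_K(2)\cdots\zeta_K(r)$, where $\kappa_1$ is the residue of $\zeta_K$. We put
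\[
Z_r(Y)=\prod_{\Nm\fp\le Y}\prod_{i=1}^r(1-\Nm\fp^{-i})^{-1},\qquad Z_0(Y)=1.
\]
This is the sum of $[M:L]^{-r}$ over a set containing all $L$ of index at most $Y$, so
\begin{equation}\label{upper}
\#\LL_r(X)\le Z_r(X)X^r.
\end{equation}
The numbers $\kappa_r$ and $Z_r(Y)$ can be exponentially large in $d$. What matters is their ratio.

\begin{lemma}\label{euler}
For $Y\ge3\Delta$ we have $Z_r(Y)\ll\kappa_r(\log Y+\vartheta)$.
\end{lemma}

\begin{proof}
It suffices to treat $r=1$, for which we adapt an argument of Stark \cite{St}. Put $\ell=\log(3\Delta)$, so that $d\ll\ell$ by Minkowski's bound. For real $1<s\le2$ the Hadamard product gives
\begin{equation}\label{hadamard}
-\frac{\zeta_K'}{\zeta_K}(s)+\sum_z\Re\frac1{s-z}=\frac1{s-1}+O(\ell),
\end{equation}
where $z$ runs over the nontrivial zeros. All terms on the left are nonnegative. At $s_1=1+1/\ell$ the sum over $z$ is therefore $O(\ell)$.

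By \cite[Lemma 3]{St} we have $|1-z|\ge1/(4\ell)$ for all $z$, except possibly for one simple real zero. For the nonexceptional $z$ and $1<s\le s_1$ this gives $|s_1-z|\le5|s-z|$, and hence $\Re(s-z)^{-1}\le25\,\Re(s_1-z)^{-1}$. In this range the logarithmic derivative of $(s-1)\zeta_K(s)$ is thus at most $(s-1+1/\vartheta)^{-1}+O(\ell)$. Integrating up to $1+\eta$ with $\eta=1/\log Y$, we obtain
\[
\zeta_K(1+\eta)\ll\kappa_1(\log Y+\vartheta).
\]
Finally, by \eqref{hadamard},
\[
\log\frac{Z_1(Y)}{\zeta_K(1+\eta)}\le\eta\sum_{\Nm\fp\le Y}\frac{\log\Nm\fp}{\Nm\fp-1}\ll-\eta\frac{\zeta_K'}{\zeta_K}(1+\eta)\ll1.\qedhere
\]
\end{proof}

\begin{lemma}\label{lower}
Let $X\ge(n\delta)^{Cn}$. Then $\#\LL_r(X)\gg\kappa_rX^r/n$, and for $r\ge2$
\[
\sum_{X/2<\Nm\fn\le X}\Nm\fn^{r-1}\gg\kappa_1X^r/n.
\]
\end{lemma}

\begin{proof}
Let $k=d+2$, and let $w$ be the density of a sum of $k$ independent uniform variables on $[0,1/(kr)]$. It is supported on $[0,1/r]$ and bounded by $kr\le3n$. Its Laplace transform satisfies $\hat w(r)\ge1/e$ and $|\hat w(s)|\le(2kr/|s|)^k$ for $\Re s>0$. We have
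\[
\sum_{L\subseteq\OO^r}w\Big(\log\frac X{[\OO^r:L]}\Big)=\int_{(r+1)}\hat w(s)X^s\prod_{i=0}^{r-1}\zeta_K(s-i)\frac{ds}{2\pi i}.
\]
Move the contour to $\Re s=r-1/2$. The pole contributes at least $\kappa_rX^r/e$. On the new line the factors with $i\le r-2$ have product at most $\prod_{j\ge1}\zeta(j+\frac12)^d=e^{O(d)}$. For the last factor we use the convexity bound \cite{Ra}
\[
|\zeta_K(\tfrac12+iy)|\le e^{O(d)}\Delta^{1/2}(1+|y|)^{d/2}.
\]
So the remaining integral is at most $n^{O(d)}\Delta^{1/2}X^{r-1/2}$. The regulator divided by the number of roots of unity is bounded below by an absolute constant \cite{Zi}. Hence $\kappa_r\ge\kappa_1\gg\Delta^{-1/2}$ by the class number formula, and the pole dominates. This proves the first bound. The second follows in the same way from the series $\zeta_K(s-r+1)$, since $e^{-1/r}>1/2$.
\end{proof}

The two lemmas together show that
\begin{equation}\label{ratio}
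\frac{Z_r(Y)X^r}{\#\LL_r(X)}\ll n(\log Y+\vartheta),\qquad Y\ge X\ge(n\delta)^{Cn}.
\end{equation}

\subsection{A mean value estimate}

The following substitute for Siegel's mean value theorem is valid also for $r=1$.

\begin{lemma}\label{mean}
Let $X\ge(n\delta)^{Cn}$ and $1\le A\le\delta^{-4}X^{1/n}$. Let $J$ be an ideal lattice with $(\Nm J)^{1/d}\ge A\delta^{-1/2}X^{-1/n}$. Then
\[
\frac1{\#\LL_r(X)}\sum_{L\in\LL_r(X)}\rho(JL\setminus0)\le e^{O(n)}A^{-n}(\log X+\vartheta).
\]
\end{lemma}

\begin{proof}
Shrinking $J$ by a real factor increases the left side, so we may assume equality in the condition on $\Nm J$. Then $P=J^{\oplus r}$ satisfies
\begin{equation}\label{detP}
X^{-1}\le\det P=A^n/X\le\Delta^{-4r},
\end{equation}
and $JL$ runs over the submodules of $P$ of index at most $X$.

For $0\ne v\in P$ define an ideal $\fc\subseteq\OO$ by $\sum_iv_i\OO=\fc J$, so that $v\in\fe P$ if and only if $\fe\mid\fc$. We apply \eqref{ext} with the summand $Kv\cap P$, and \eqref{upper} in rank $r-1$. The number of our submodules that contain $v$ is then at most $Z_{r-1}(X)X^{r-1}$ times the number of divisors of $\fc$. At least half of the divisors $\fe$ satisfy $\Nm\fe^2\le\Nm\fc$. For these, \eqref{amgm} gives $\|v\|\ge\sqrt d\,c_\fe$, where $c_\fe^d=\Nm\fe^2\,\Nm J$. Thus
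\begin{equation}\label{divisor}
\sum_L\rho(JL\setminus0)\le2Z_{r-1}(X)X^{r-1}\sum_\fe\sum_{\substack{v\in\fe P\\ \|v\|\ge\sqrt dc_\fe}}\rho(v).
\end{equation}

If $\Nm(\fe J)\le1/\Delta$, then $\Nm\fe\le1/\det J\le X$. By \eqref{idealtheta} these $\fe$ contribute to the double sum at most
\[
\frac{2^r}{\det P}\sum_{\Nm\fe\le X}\Nm\fe^{-r}\le\frac{2^r}{\det P}\cdot\frac{Z_r(X)}{Z_{r-1}(X)}.
\]
For the other $\fe$ we write $\rho(v)=\rho(v/\sqrt2)^2\le c_\fe^{-3d/4}\rho(v/\sqrt2)$. By \eqref{poisson}, \eqref{idealtheta} and \eqref{detP} they contribute at most
\[
2^{n/2}(2\sqrt\Delta)^r\zeta_K(3/2)(\Nm J)^{-3/4}\le e^{O(n)}\Delta^r(\det P)^{-3/4}\le\frac{e^{O(n)}}{\det P}.
\]
Hence \eqref{divisor} is at most $e^{O(n)}A^{-n}Z_r(X)X^r$, and \eqref{ratio} completes the proof.
\end{proof}

\section{Random submodules}\label{sec4}

\subsection{Sampling}

We combine the law of the span of random $\fp$-adic vectors, as in \cite{FW}, with Kalai's method \cite{Ka} for generating factored integers. For ideals in a field of fixed degree see also \cite{Ch}.

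\begin{lemma}\label{sample}
Given a module lattice $M\subseteq K^r$ and an integer $Y\ge2$, there is an algorithm that either fails or returns a submodule of index at most $Y$. It returns each such submodule $M'$ with probability at least $[M:M']^{-r}/Z_r(Y)$. Its expected running time is polynomial in the length of the input and $\log Y$.
\end{lemma}

\begin{proof}
For each $\fp$ with $\Nm\fp\le Y$, independently, let $M'_\fp$ be the span of $r$ Haar-random elements of the completion $M_\fp$. At the other primes let $M'_\fp=M_\fp$. Put $\pi_\fp=1-\prod_{i=1}^r(1-\Nm\fp^{-i})$. The $r$ elements lie in a given submodule of index $j$ with probability $j^{-r}$, and then generate it with probability $1-\pi_\fp$. So each $M'$ of index at most $Y$ occurs with probability $[M:M']^{-r}/Z_r(Y)$. We have to simulate this experiment without visiting all $\fp$.

Call $\fp$ active if $M'_\fp\ne M_\fp$. This has probability $\pi_\fp\le2/p$, where $p$ is the prime below $\fp$. For each $1\le j\le d$, mark every integer $2\le m\le Y$ independently with probability $2/m$. The probability that no integer in $(k,m]$ is marked is $\binom k2/\binom m2$. So the largest mark up to $m$ is distributed as the larger element of a random two-element subset of $\{1,\dots,m\}$. In this way the marks can be generated directly in decreasing order. Their expected total number is $O(d\log Y)$, with an exponential tail.

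If a prime $p$ is marked in the $j$-th list, take the $j$-th prime $\fp$ above $p$ in a fixed ordering. If it exists and $\Nm\fp\le Y$, declare it active with probability $p\pi_\fp/2$. This produces the set of active primes with the correct law.

For an active $\fp$ we need $r$ vectors in $M/\fp M$ conditioned to be linearly dependent. We first draw the least $i$ for which the $i$-th vector depends on the preceding ones, an index with an explicit rational distribution, and then draw the vectors in turn. We lift them uniformly to $M/\fp^kM$, where $k=\lceil\log_2Y\rceil$. This determines $M'_\fp+\fp^kM_\fp$, which equals $M'_\fp$ whenever $[M:M']\le Y$. We intersect the corresponding submodules of $M$, and return the result if its index is at most $Y$.
\end{proof}

\subsection{Comparison with the invariant measure}

We now prove Proposition \ref{haar}, which is not used later. The space of all module lattices is a finite union of quotients of $\mathrm{GL}_r(K_\R)$ by discrete subgroups. Let $\tilde\mu$ be the measure on it induced by a fixed Haar measure. It is the product of $\mu$ and a Haar measure on the covolume. Put $U=X\Delta^{r/2}$, and let $\mu'$ be the probability measure proportional to $(\det\Lambda)^r\,d\tilde\mu(\Lambda)$ on $\det\Lambda\le U$. Under $\mu'$ the rescaled lattice has law $\mu$, and $(\det\Lambda/U)^r$ is independent of it and uniform on $[0,1]$.

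Let $g$ be Haar-random in the ball $\mathcal B=\{\|g-\one\|\le2^{-n}n^{-2}\}$, on which $|g|^r=1+O(2^{-n})$. It suffices to show that the law of $\Lambda=g^{-1}L$ is within $O(2^{-n})$ of $\mu'$ in total variation. Its density with respect to $\tilde\mu$ is proportional to
\[
F(\Lambda)=\#\{g\in\mathcal B\cap\Hom(\Lambda,\OO^r):|g|\det\Lambda\le U\}.
\]

Let $\Omega$ be the set where $\lambda_1(\fd^{-1}\Lambda)\ge X^{1/(2n)}$. For $\Lambda\in\Omega$, \eqref{transfer} shows that $\Hom(\Lambda,\OO^r)$ has a fundamental domain of diameter at most $n^4X^{-1/(2n)}$. By \eqref{hom} it therefore has $(1+O(2^{-n}))c(\det\Lambda)^r$ points in $\mathcal B$, with $c$ independent of $\Lambda$. The condition $|g|\det\Lambda\le U$ is equivalent to $\det\Lambda\le U$ unless $(\det\Lambda/U)^r=1+O(2^{-n})$. So on $\Omega$ a suitable multiple of $F\tilde\mu$ is within $O(2^{-n})$ of $\mu'$. It remains to show that both probability laws give mass $O(2^{-n})$ to the complement of $\Omega$.

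If $g^{-1}L\notin\Omega$, then $\lambda_1(JL)\le1$ for $J=\frac12X^{-1/(2n)}\fd^{-1}$. By Lemma \ref{mean} and \eqref{stark} this has probability at most $e^{O(n)}\delta^{n/2}X^{-1/2}(\log X+\vartheta)\ll2^{-n}$. Under $\mu'$ we may assume that $\det\Lambda\ge2^{-n}U$. For $r=1$ this implies $\Lambda\in\Omega$ by \eqref{amgm}. For $r\ge2$ the mean number of nonzero lattice points in a ball, over an $\mathrm{SL}_r(K_\R)$-orbit, is the volume of the ball divided by the covolume \cite{Si,We}. Applied to $\fd^{-1}\Lambda$, this bounds the probability in question by $4^n\Delta^{r/2}X^{-1/2}\ll2^{-n}$.\qed

\section{The reduction}\label{sec5}

The large size of $X$ in Theorem \ref{thm1} serves only to absorb a rounding error. For the applications we record how this error depends on the available bases.

\begin{prop}\label{main}
Let $R\ge1$ and $X^{1/n}\ge R(n\delta)^C$, and suppose we have a $(\gamma,\eps)$-solver for $\LL_r(X)$. Let $M\subseteq K^r$ be a module lattice and $\lambda=\lambda_n(M)$. Suppose we also have an auxiliary routine which, for every submodule $M'\subseteq M$ of finite index, finds with probability at least $1/2$ a set of $n$ independent vectors in $(M')^*$ of length at most
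\begin{equation}\label{aux}
R\max\big(\lambda_n((M')^*),1/\lambda\big).
\end{equation}
Then one can find in polynomial time $n$ independent vectors in $M$ of length
\[
\ll\gamma\,\delta\sqrt{r(r+\log d)}\,\lambda.
\]
\end{prop}

The final bound does not depend on $R$. Theorem \ref{thm1} follows on taking the LLL algorithm as the auxiliary routine, with $R=4^n$.

If $(\log X+\vartheta)/\eps>2^n$, we have enough time to solve $2$-SIVP directly. For the rest of this section we therefore assume that
\begin{equation}\label{wlog}
\log X+\vartheta\le2^n\eps.
\end{equation}

\subsection{The algorithm}

Let $A$ be a large absolute constant, to be fixed before $C$, and put
\[
\xi=A\sqrt\delta\,X^{-1/n},\qquad\tau=\big\lceil10\sqrt{r+\log d}\,\big\rceil\ll\sqrt n.
\]
Let $t$ be the power of $2$ with
\begin{equation}\label{t}
2\xi\lambda/\sqrt d\le t<4\xi\lambda/\sqrt d.
\end{equation}
We do not know $\lambda$, but the LLL algorithm leaves only $O(n)$ candidates for $t$. We try them all and analyze the correct one. Put
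\[
Y=\Big\lceil X+\frac{(2\tau t)^nX\Delta^{r/2}}{\det M}\Big\rceil,\qquad\phi(h)=t^{-D}\rho(h/t-\tau\one).
\]
The function $\phi$ is a probability density on $E$. One \emph{trial} consists of the following steps, and is abandoned if one of them fails.
\begin{enumerate}
\item Sample $M'\subseteq M$ by Lemma \ref{sample}.
\item Convert the output of the auxiliary routine into a basis of $(M')^*$. Row by row, this gives a basis $b_1,\dots,b_D$ of $\Hom(M',\OO^r)$.
\item Sample $h\in E$ with density $\phi$. Round the coordinates of $h^{-1}$ in this basis to the nearest integers, and call the result $g\in\Hom(M',\OO^r)$.
\item If $L=gM'$ belongs to $\LL_r(X)$, submit it to the solver. If the answer $v$ lies in $L$, record the vector $g^{-1}v\in M$.
\end{enumerate}

\subsection{Good lattices}

With $J_i$ as in Lemma \ref{flag}, define
\[
I_0=\xi\fd^{-1},\qquad I_i=\tfrac t2(\fd J_i)^{-1}\quad(1\le i\le r).
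\]
By \eqref{t} each of these satisfies $(\Nm I_i)^{1/d}\ge\xi/\delta=A\delta^{-1/2}X^{-1/n}$. Call $L\in\LL_r(X)$ \emph{good} if $\rho(I_iL\setminus0)\le1/(30r)$ for $0\le i\le r$. By Lemma \ref{mean}, Markov's inequality and \eqref{wlog}, the proportion of $L$ that are not good is at most $e^{O(n)}A^{-n}\eps$. We fix $A$ so that this is at most $\eps/2$.

Let $L$ be good. Since $1/30<e^{-\pi}$, we have
\begin{equation}\label{goodmin}
\lambda_1(\fd^{-1}L)\ge1/\xi.
\end{equation}
By \eqref{hom} and Lemma \ref{flag}, the lattice $H=t^{-1}\Hom(L,M)$ satisfies
\[
\rho(\tfrac12H^\vee)\le\prod_{i=1}^r\rho(I_iL)\le e^{1/30}<1.1.
\]
So, up to the dilation by $t$, Lemma \ref{gauss} applies to the measure
\[
\nu_L(f)=\det\Hom(L,M)\cdot\phi(f),\qquad f\in\Hom(L,M).
\]
Call $f$ \emph{admissible} if $\|f/t-\tau\one\|_\op\le\tau/2$. The singular values of such an $f$ lie in $[\tau t/2,3\tau t/2]$.

\begin{lemma}\label{spread}
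Let $L$ be good, let $0\ne v\in L$, and let $W$ be a proper real subspace of $K_\R^r$. The admissible $f$ with $fv\notin W$ have $\nu_L$-mass at least $1/4$.
\end{lemma}

\begin{proof}
The unit sphere of $\mathbb{C}^r$ has a $\frac14$-net with at most $9^{2r}$ points. If $f$ is not admissible, then $\Re\big(\bar u^\top\sigma(f/t-\tau\one)u'\big)\ge\tau/4$ for some embedding $\sigma$ and some $u,u'$ in the net. Each of these linear forms has norm at most $1$ on $E$. By Lemma \ref{gauss} the inadmissible $f$ have mass at most $1.1\,d\,9^{4r}e^{-\pi\tau^2/16}\le0.1$.

Since $v$ is a nonzero vector in $K^r$, we have $Ev=K_\R^r$. So the $f$ with $fv\in W$ lie in a hyperplane and have mass at most $0.55$. The total mass is at least $0.9$.
\end{proof}

\subsection{The distribution of the query}

The next lemma is the precise form of \eqref{theta}.

\begin{lemma}\label{unfold}
Let $L$ be good and let $f\in\Hom(L,M)$ be admissible. The probability that a trial produces $M'=fL$ and $g=f^{-1}$ is
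\[
\gg\frac{\nu_L(f)}{Z_r(Y)[\OO^r:L]^r}.
\]
This remains true if step {\rm(3)} is carried out with polynomially many bits.
\end{lemma}

\begin{proof}
Put $M'=fL$. Then $\det M'=|f|\det L$ and $[M:M']\le Y$. Step (1) returns $M'$ with probability at least
\begin{equation}\label{p1}
\frac1{Z_r(Y)}\Big(\frac{\det M}{|f|\det L}\Big)^r.
\end{equation}

From \eqref{goodmin} we get $\lambda_1(\fd^{-1}M')\ge t/\xi$, and so $\lambda_n((M')^*)\le n\xi/t$ by \eqref{transfer}. Also $1/\lambda\le4\xi/t$ by \eqref{t}. With probability at least $1/2$, step (2) therefore yields $\|b_j\|\le4n^2R\xi/t$ for all $j$. Assume this, and put
\[
\mathcal P=\Big\{\sum_jx_jb_j:|x_j|\le\frac12-\frac1{4D}\Big\}.
\]
The volume of $\mathcal P$ is at least $\frac12\det\Hom(M',\OO^r)$. The matrix $f^{-1}$ lies in $\Hom(M',\OO^r)$, and step (3) returns it whenever $h^{-1}\in f^{-1}+\mathcal P$. This event has probability
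\begin{equation}\label{integral}
\int_{f^{-1}+\mathcal P}\phi(x^{-1})|x|^{-2r}\,dx.
\end{equation}

Let $x=f^{-1}+z$ with $z\in\mathcal P$. Our assumption on $X$ gives
\[
\|fz\|_\op\le3\tau n^4R\xi\le n^{-2}.
\]
Since $x^{-1}=(\one+fz)^{-1}f$, it follows that $\|x^{-1}-f\|/t\ll\sqrt n\,\tau n^{-2}\ll1/n$. As $\|f/t-\tau\one\|\ll n$, we conclude that $\phi(x^{-1})\gg\phi(f)$. Moreover
\[
|x|^{-2r}\ge|f|^{2r}(1+n^{-2})^{-2rn}\gg|f|^{2r}.
\]
By \eqref{hom} the integral \eqref{integral} is therefore
\begin{equation}\label{p2}
\gg\Delta^{r^2/2}\Big(\frac{\det\OO^r}{|f|\det L}\Big)^r|f|^{2r}\phi(f).
\end{equation}
In the product of \eqref{p1} and \eqref{p2} the powers of $|f|$ cancel, and another application of \eqref{hom} gives the stated bound.

As for the precision, generate $h$ from $D$ uniform variables by inverting the normal distribution function. On the event $h^{-1}\in f^{-1}+\mathcal P$, the standardized Gaussian coordinates are $O(n)$, the matrix $h$ has bounded condition number, and the coordinates of $h^{-1}$ have distance at least $1/(4D)$ from $\frac12+\Z$. On this event polynomially many bits determine $g$ exactly, and no other event was used.
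\end{proof}

\subsection{Completion of the proof}

Let $W$ be a proper real subspace of $K_\R^r$. Let $p(L)$ be the probability that the solver returns a vector satisfying \eqref{short} on input $L$. The sum of $p(L)$ over the good $L$ is at least $\frac\eps2\#\LL_r(X)$. If $v$ satisfies \eqref{short} and $f$ is admissible, then by \eqref{t}
\begin{equation}\label{final}
\|fv\|\le2\tau t\cdot\gamma\sqrt{n\delta}\,X^{1/n}\le8A\gamma\delta\tau\sqrt r\,\lambda.
\end{equation}

The events in Lemma \ref{unfold} are disjoint for distinct pairs $(L,f)$, and the solver sees only $L$. We may thus sum first over $f$, using Lemma \ref{spread}, and then over $v$ and $L$. A trial records a vector outside $W$ of length at most \eqref{final} with probability
\[
\gg\sum_{L\text{ good}}\frac{p(L)}{Z_r(Y)X^r}\gg\frac{\eps}{n(\log Y+\vartheta)},
\]
by \eqref{ratio}. Apply this with $W$ the span of those vectors recorded so far that satisfy the bound \eqref{final}. After $O(n^2(\log Y+\vartheta)/\eps)$ trials this span is the whole space with probability at least $1/2$. We select $n$ independent vectors greedily, in order of (approximate) length, from all recorded vectors. Since $\log Y$ is polynomially bounded, this proves Proposition \ref{main} and with it Theorem \ref{thm1}.\qed

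\section{Applications}\label{sec6}

Theorems \ref{thm2} and \ref{thm3} will be proved together. In this section $r\ge2$ and $K=\Q(\zeta)$, where $\zeta$ is a primitive $m$-th root of unity; the case $m=1$ is allowed. ``Rounding'' in $K_\R$ refers to the basis $1,\zeta,\dots,\zeta^{d-1}$ of $\OO$, so that all conjugates of a rounding error are at most $d/2$ in absolute value. Multiplication by $\zeta$ is an isometry. We have $\delta\le d$ by Hadamard's inequality, $m\le2d^2$ and $m\in\fd$. By \eqref{stark} we have $\vartheta\le n^{O(1)}$.

\subsection{Lattices with cyclic quotient}

Let $\mathcal C(X)$ be the family of all $L(\fn,a)$ with $X/2<\Nm\fn\le X$. The lattice \eqref{cyclic} has index $\Nm\fn$, and the pair $(\fn,a)$ can be read off from it in polynomial time.

We claim that $\kappa_r/\kappa_1\le\zeta_K(2)^2\le n^{O(1)}$. The first inequality is clear from the Euler product. The primes $\fp\nmid m$ have $\Nm\fp\equiv1\bmod m$, and at most $d$ of them have a given norm. They contribute $O(1)$ to $\sum\Nm\fp^{-2}$. If $m=p^jm'$ with $j\ge1$ and $p\nmid m'$, there are at most $m'$ primes above $p$, each of norm at least $\max(p,m')$. They contribute at most $1/p$. So $\log\zeta_K(2)\ll\log(2m)$, as claimed.

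By \eqref{upper} and Lemmas \ref{euler} and \ref{lower} it follows that
\begin{equation}\label{proportion}
\#\mathcal C(X)\ge\frac{\#\LL_r(X)}{n^{O(1)}\log X},\qquad X\ge n^{Cn}.
\end{equation}
A solver for $\mathcal C(X)$ is therefore a solver for $\LL_r(X)$, with a polynomially smaller probability of success.

Fix $\fn$, put $Q=(\Nm\fn)^{1/d}$, and for $1\le T\le Q$ let
\[
L_T=\mathrm{diag}(T/Q,1,\dots,1)\,L(\fn,a).
\]
Then
\begin{equation}\label{dual}
L_T^*=\{(Qw/T,\,y'-wa):w\in\fn^{-1},\ y'\in\OO^{r-1}\}.
\end{equation}

\begin{lemma}\label{balanced}
Let $c>3$, and let $I$ be an ideal lattice of norm $1$. For uniformly random $a$, each of the inequalities
\[
\lambda_1(IL_T)\ge T^{1/r}/c,\qquad\lambda_1(L_T^*)\ge T^{-1/r}/c
\]
fails with probability at most $(3/c)^n$.
\end{lemma}

\begin{proof}
Put $B=T^{1/r}/c$. The vectors of $IL_T$ are the $(Tx_1/Q,x')$ with $x'\in I^{\oplus(r-1)}$ and $x_1\equiv a\cdot x'\bmod\fn I$. The nonzero ones with $x'=0$ have length at least $T>B$. If some $x'\ne0$ has length at most $B$, then $B\ge1$, and by \eqref{pack} there are at most $(3B)^{n-d}$ such $x'$. Fix one of them and put $J=\fn I+\sum_{i\ge2}x_i\OO$, so that $\Nm J\le B^d$. Then $a\cdot x'$ is uniform among the $Q^d/\Nm J$ classes of $J/\fn I$. By \eqref{pack} at most $(3BQ/T)^d/\Nm J$ of these contain an element of length at most $BQ/T$. The probability of failure is thus at most $(3B)^nT^{-d}=(3/c)^n$.

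Now put $B=T^{-1/r}/c<1$. A nonzero vector \eqref{dual} of length at most $B$ has $0<\|w\|\le BT/Q\le B$. If such $w$ exist, then $BT\ge1$, and there are at most $(3BT)^d$ of them. Fix one and put $J=\OO+w\OO$, so that $\Nm J\le B^d$. The $r-1$ elements $wa_i$ are independent and uniform in $J/\OO$. By \eqref{pack} each has a representative of length at most $B$ with probability at most $(3B)^d$. The probability of failure is at most $(3B)^nT^d=(3/c)^n$.
\end{proof}

If both inequalities hold with $I=\OO$, then \eqref{transfer} and $\fd^{-1}\subseteq m^{-1}\OO$ give
\begin{equation}\label{minima}
\lambda_n(L_T)\le cmnT^{1/r},\qquad\lambda_n(L_T^*)\le cmnT^{-1/r}.
\end{equation}

From now on we assume the hypotheses of Theorem \ref{thm2} or of Theorem \ref{thm3}.

\subsection{Short elements in ideals}

The following lemma uses the iteration of \cite{Aj,MR,LM,PR} in the form of \cite{GPV}. The difference is that our approximation factor does not depend on $q$.

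\begin{lemma}\label{ideal}
In every fractional ideal $\fa$ one can find in polynomial time a nonzero element of length at most $\Gamma(\Nm\fa)^{1/d}$, where $\Gamma=1$ if $K=\Q$, and $\Gamma=\gamma n^{O(1)}$ otherwise.
\end{lemma}

\begin{proof}
The case $K=\Q$ is trivial, so we may assume that $q$ is prime. We may also assume that $\eps\ge2^{-n}$, as otherwise there is time to use \cite{MV}. Put $\alpha=(\Nm\fa)^{1/d}$. Suppose we know a nonzero element of $\fa$ of length $B$. We show how to find one of length at most $\max(B/2,\Gamma\alpha)$ with probability $\gg\eps$. The lemma then follows by iteration.

The known element gives a basis of $\fa^{\oplus r}$ with vectors of length at most $nB$. Let $C_1$ be a large absolute constant, and let $s$ be the least power of $2$ exceeding $n^{C_1}\max(B,\alpha q^{1-1/r})$. For a width this large, the sampler of \cite{GPV}, in the exact form of \cite[Lemma 2.3]{BLPRS}, draws $y=(y_1,y')\in\fa^{\oplus r}$ with probability proportional to $\rho(y/s)$. Suppose that
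\begin{equation}\label{unit}
y_1\notin\fp\fa\quad\text{for all }\fp\mid q.
\end{equation}
Then there is a unique $a$ modulo $q$ such that $y$ lies in
\[
H_a=\{y\in\fa^{\oplus r}:y'\equiv-y_1a\bmod q\fa\}=q\fa\,L(q,a)^*.
\]
We ask the solver for $v\in L(q,a)$ and return $y\cdot v/q\in\fa$. If $v$ satisfies \eqref{short} and $\|y\|\le s\sqrt n$, this element has length at most
\[
\gamma n^{3/2}sq^{1/r-1}\le\gamma n^{O(1)}\max(Bq^{-1/2},\alpha)\le\max(B/2,\Gamma\alpha).
\]

It remains to bound the probability. We have $H_a^\vee\cong(q\fa\fd)^{-1}L(q,a)$. Lemma \ref{balanced} with $T=Q=q$ and $c=12$ shows that
\[
\lambda_1(sH_a^\vee)\ge n^{C_1-1}/12
\]
for all $a$ outside a proportion $4^{-n}\le\eps/2$. Fix such an $a$ and a successful answer $v$. By \eqref{bana}, Lemma \ref{gauss} applies to $H_a/s$ with centre $0$; let $\nu$ be the corresponding measure. It also applies to the larger lattice $\fa^{\oplus r}/s$. Since $H_a$ has index $q^{n-d}$, each $y\in H_a$ is drawn with probability at least $q^{d-n}\nu(y/s)/1.1$.

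The $y$ with $y\cdot v=0$ have mass at most $0.55$. Those with $\|y\|>s\sqrt n$ have mass at most $0.05$, by \eqref{bana}. Let $\fp\mid q$. By \eqref{bana}, $H_a$ has a basis with vectors of length at most $12sn^{3-C_1}$, and one of them, say $z$, has $z_1\notin\fp\fa$. On each coset $y+\Z z$ the condition $y_1+kz_1\in\fp\fa$ confines $k$ to at most one class modulo $q$. The weights along the coset are Gaussian of width $s/\|z\|$, so this class has relative mass $O(1/q+\|z\|/s)$. Summing over at most $d$ primes $\fp$, we see that \eqref{unit} fails on a set of mass at most $0.1$.

A mass of at least $0.2$ remains. Summing over $v$ and the $q^{n-d}$ values of $a$ gives a probability $\gg\eps$ of success.
\end{proof}

\subsection{Changing the modulus}

Next we use modulus switching, as in \cite{BLPRS}. An unbiased rounding keeps the loss bounded for $K=\Q$. Put
\[
X=\Big(\frac q{d\Gamma}\Big)^d,\qquad\gamma_1=14\gamma d(d\Gamma)^{1/r}.
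\]
The lower bound for $q$ in either theorem implies that
\begin{equation}\label{room}
X^{1/n}\ge\gamma_1n^{C'},
\end{equation}
where $C'$ is as large as we wish if $C$ is large enough.

\begin{lemma}\label{switch}
One can implement a $(\gamma_1,\eps/4)$-solver for $\mathcal C(X)$ in polynomial time.
\end{lemma}

\begin{proof}
Let $L(\fn,a)$ be the input. With probability at least $1/2$, independently of $a$, Lemma \ref{ideal} gives $0\ne w\in\fn$ with $\|w\|\le q/d$. Rounding $q/w$ and multiplying by $w$, we obtain $\tilde q\in\fn$ with $|\sigma(\tilde q)-q|\le q/2$ for all $\sigma$. Lift $a$ at random to a uniform class modulo $\tilde q$, and represent it by a vector over $\OO$. Then $L(\tilde q,a)\subseteq L(\fn,a)$.

Let $u_2,\dots,u_r\in K_\R$ have independent coordinates in the basis $(\zeta^j)$, each with density $1-|x|$ on $[-1,1]$. Then $\theta_i=(a_i+u_i)/\tilde q$ is uniform modulo $\OO$. Given the class of $\theta_i$, each coordinate of $u_i$ takes two values $x$ and $x-1$, with probabilities $1-x$ and $x$. So $u_i$ has conditional mean zero. Let $a_i'\in\OO$ be the rounding of $q\theta_i$, and put $u_i'=q\theta_i-a_i'$. Then $a'$ is uniform modulo $q$, and the $u_i'$ have mean zero and are independent of this class. Hence, given $a'$ modulo $q$, the errors
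\[
e_i=a_i-\frac{\tilde q}qa_i'=\frac{\tilde q}qu_i'-u_i
\]
are independent with mean zero. Their conjugates are at most $2d$ in absolute value.

With probability at least $\eps$ the solver returns a vector $x\in L(q,a')$ satisfying \eqref{short}. Write $x_1=qk+a'\cdot x'$ with $k\in\OO$, and put
\[
\tilde x_1=\tilde qk+a\cdot x'=\frac{\tilde q}qx_1+\sum_{i\ge2}e_ix_i.
\]
Then $(\tilde x_1,x')$ is a nonzero vector in $L(\tilde q,a)$. The last sum has conditional mean square at most $4d^2\|x\|^2$. With conditional probability at least $3/4$ we thus have
\[
\|(\tilde x_1,x')\|\le7d\|x\|\le7d\gamma\sqrt{n\delta}\,q^{1/r}\le\gamma_1\sqrt n\,(\det L(\fn,a))^{1/n}.
\]
The total probability is at least $3\eps/8$. Polynomially many bits of the $u_i$ determine $a'$ except with probability $\eps/8$.
\end{proof}

\subsection{A deformation argument}

By Lemma \ref{switch} and \eqref{proportion} we have a solver for $\LL_r(X)$, but $X$ may be too small for Theorem \ref{thm1}. In view of \eqref{room}, Proposition \ref{main} applies whenever there is an auxiliary routine with $R\le\gamma_1n^{O(1)}$. It then solves $\gamma_2$-SIVP with
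\begin{equation}\label{gamma2}
\gamma_2\asymp\gamma_1\delta\sqrt{r(r+\log d)}.
\end{equation}
We construct such a routine by moving slowly along the path $L_T$, improving the known vectors in $L_T$ and $L_T^*$ in turn. The path is the one used for ``gradual feeding'' in lattice reduction \cite{HN,NSV}.

Let $X'=(2^n\delta)^{C_0n}$, where $C_0$ is a large absolute constant, sufficient for Theorem \ref{thm1} and \eqref{proportion}. Let $L(\fn,a)\in\mathcal C(X')$. We consider the $O(n^2)$ values $T=2^{-j}Q$ in $[1,Q]$, for which $L_T\subseteq K^r$. By Lemma \ref{balanced} with a large absolute constant $c$, at least half of the $a$ satisfy \eqref{minima} for all these $T$. Fix such an $a$, and put
\[
S=cmn\gamma_2+\Gamma+n^2\le\gamma_1n^{O(1)}.
\]

Suppose that we know
\begin{equation}\label{invariant}
n\text{ independent vectors in }L_T^*\text{ of length at most }2ST^{-1/r}.
\end{equation}
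These lie in $(M')^*$ for every submodule $M'\subseteq L_T$. By \eqref{minima} they satisfy \eqref{aux} for $M=L_T$ with $R=2cmnS$. So Proposition \ref{main} finds $n$ independent vectors in $L_T$ of length at most $\gamma_2\lambda_n(L_T)\le ST^{1/r}$. These in turn satisfy \eqref{aux} for $M=L_T^*$ with the same $R$. A second application of Proposition \ref{main} gives $n$ independent vectors in $L_T^*$ of length at most $ST^{-1/r}$. Halving their first coordinates, we obtain \eqref{invariant} with $2T$ in place of $T$.

To start the induction at the value $T\in[1,2)$, use Lemma \ref{ideal} to find $0\ne w\in\fn^{-1}$ with $\|w\|\le\Gamma/Q$. If $y'$ is the rounding of $wa$, the vector \eqref{dual} has length at most $\Gamma+n^2$. We take this vector, the last $r-1$ standard unit vectors, and their multiples by $1,\zeta,\dots,\zeta^{d-1}$. They satisfy \eqref{invariant}.

Each of the $O(n^2)$ calls is repeated often enough for all of them to succeed with probability at least $1/2$. At $T=Q$ we arrive at a nonzero vector of length at most $SQ^{1/r}$ in $L(\fn,a)$. We have thus built an $(S,1/4)$-solver for $\mathcal C(X')$. By \eqref{proportion} and Theorem \ref{thm1} we can now solve $\gamma_1n^{O(1)}$-SIVP for every module lattice in $K^r$.

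This algorithm is an auxiliary routine with $R\le\gamma_1n^{O(1)}$ for an arbitrary $M\subseteq K^r$. A last application of Proposition \ref{main}, with the solver for $\LL_r(X)$, solves $\gamma_2$-SIVP for $M$. If $K=\Q$, then $\gamma_1=14\gamma$, and \eqref{gamma2} gives $\gamma_2\ll\gamma n$. This is Theorem \ref{thm2}. In general $\gamma_2\le\gamma^{1+1/r}n^{O(1)}$, which is Theorem \ref{thm3}.\qed

\end{document}
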